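\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fd}{\mathfrak d}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Hc}{H^{1}_{\mathrm{cris}}}
\newcommand{\Hd}{H^{1}_{\mathrm{dR}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{examples}[lemma]{Examples}

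\begin{document}

\title[Period, index and Newton slopes]{Period, index and Newton slopes for abelian varieties over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ with potentially good reduction over a $p$-adic field, and let $\lambda_1\leq\dots\leq\lambda_{2g}$ be the Newton slopes of its reduction. We prove that a torsor of period $P$ under $A$ has index at most a constant times $P^{\kappa}$, where $\kappa=\max_i\, i/(1+\lambda_1+\dots+\lambda_i)$, and that this exponent is attained after a finite extension of the base field. For $g\geq 2$, the classical exponent $g$ is correct only for ordinary reduction. For supersingular reduction the correct exponent is $2g/(g+1)$.
\end{abstract}

\maketitle

\section*{0. Introduction}

In \cite{ta}, Tate identified the group $H^1(k,A)$ of torsors under an abelian variety $A$ over a $p$-adic field $k$ with the group of characters of $A^\vee(k)$. This theorem underlies Lichtenbaum's duality for curves \cite{li69}, and Gonz\'alez-Avil\'es \cite{ga} has extended it to commutative algebraic groups. One of its first applications was to the period-index problem. The \emph{period} $P(X)$ of a torsor $X$ is its order in $H^1(k,A)$, and its \emph{index} $I(X)$ is the greatest common divisor of the degrees of its closed points. Duality computes the period, which is the order of the character attached to $X$. It does not compute the index, because for this one must know which norm groups the character annihilates. For the multiplicative group that information is supplied by local class field theory, which has no known counterpart for abelian varieties.

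Let $g=\dim A\geq 1$. Lang and Tate \cite{lt} proved that $P\mid I\mid P^{2g}$, and that $I=P$ if $A$ has good reduction and $p\nmid P$. Lichtenbaum \cite{li68} proved that $I=P$ if $g=1$. Gerritzen \cite{ge} treated split totally degenerate reduction, where $I\mid P^{g}$ and equality can occur. Clark \cite[Theorem 2]{cl} proved that $I\leq g!\,P^{g}$ if $A$ is principally polarized and $P$ is odd; see also \cite{cl4}. These results leave undetermined the size of the index when $A$ has good reduction and $P$ is a power of $p$. We determine its exact rate of growth. The exponent depends on the Newton polygon of the reduction and is often not an integer.

For a sequence of slopes $0\leq\lambda_1\leq\dots\leq\lambda_h$, set
\begin{equation}\label{kappa}
\kappa(\lambda_1,\dots,\lambda_h)=\max_{1\leq i\leq h}\ \frac{i}{1+\lambda_1+\dots+\lambda_i}\,.
\end{equation}
Thus $1/\kappa$ is the slope of the line from $(0,-1)$ that touches the Newton polygon from below. If $A$ has potentially good reduction, $\kappa(A)$ denotes the number \eqref{kappa} for the $2g$ Newton slopes of its reduction. Our main result is the following.

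\begin{theorem}\label{main}
Let $A$ be an abelian variety with potentially good reduction over a $p$-adic field $k$.
\begin{enumerate}
\item[(i)] There is a constant $C$ such that every torsor $X$ under $A$ has a closed point of degree at most $C\,P(X)^{\kappa(A)}$. In particular, $I(X)\leq C\,P(X)^{\kappa(A)}$.
\item[(ii)] After a finite extension of $k$, there are a constant $c>0$ and torsors $X$ of arbitrarily large period with $I(X)\geq c\,P(X)^{\kappa(A)}$.
\end{enumerate}
If $A$ has good reduction, then any totally ramified extension of degree $g$ suffices in {\rm (ii)}, and no extension is needed if the characteristic polynomial of Frobenius has no multiple roots.
\end{theorem}

There is no restriction on $p$, on the ramification of $k$ or on the polarizations of $A$. For abelian surfaces, the exponent is $2$, $3/2$ or $4/3$ according as the reduction has $p$-rank $2$, $1$ or $0$. For supersingular reduction it is $2g/(g+1)$, which is less than $2$ in every dimension.

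Theorem \ref{main} follows from a statement about individual divisible families of torsors. An invariant differential $\omega$ on $A^\vee$ defines the character $x\mapsto\Tr_{k/\Q_p}\int_0^x\omega \bmod\Z_p$ of $A^\vee(k)$, and hence a torsor $X_\omega$. These torsors form a subgroup of finite index in $H^1(k,A)$. If $A$ has good reduction, then $\omega$ is also a linear form on the crystalline cohomology $D$ of the reduction. Let $D_\omega$ be the smallest quotient isocrystal of $D$ through which this form factors, and let $\kappa(\omega)$ be the number \eqref{kappa} for the slopes of $D_\omega$.

\begin{theorem}\label{main2}
Assume that $A$ has good reduction and fix $\omega\neq 0$. Then, as $a\to\infty$,
\[
P(X_{\omega/p^a})=p^{\,a+O(1)}\qquad\text{and}\qquad I(X_{\omega/p^a})=p^{\,\kappa(\omega)a+O(1)}.
\]
Further, as $X$ ranges over all torsors under $A$,
\[
\limsup_{P(X)\to\infty}\ \frac{\log I(X)}{\log P(X)}=\max_{\omega\neq 0}\,\kappa(\omega).
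\]
\end{theorem}

The same exponents occur for Brauer classes on the function field of $A^\vee$ (Corollary \ref{brauer}).

The two bounds have independent proofs. The lower bound (Section \ref{lower}) comes from the crystalline cohomology of the multiple fiber of the regular model of $X$. That model is due to Raynaud; see \cite[\S8]{llr}. For the upper bound (Section \ref{upper}) we construct the Eisenstein polynomial of a field that nearly splits $X$. The linearized equations are solved by Pontryagin duality from a Schwarz lemma for iterates of Frobenius (Section \ref{schwarz}), which is the main new ingredient. Its proof uses the divided Frobenius familiar from the theory of displays \cite{zi}, and a form of Dwork's trick. The expansion of abelian integrals in Proposition \ref{cartier} goes back to Cartier and Honda; see \cite[\S V]{ka}. Norm maps of formal groups in a given tower of fields were studied by Hazewinkel \cite{ha}, among others.

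We do not treat abelian varieties of positive potential toric rank, or local fields of positive characteristic.

\section*{Use of AI disclosure}

This paper was written by an AI system. Its proofs have not been checked by a human referee or by a proof assistant.

\section{Preliminaries}

Throughout, $k$ is a finite extension of $\Q_p$ with ring of integers $\cO$, uniformizer $\pi$, residue field $\F_q$, absolute ramification index $e$ and absolute different $\fd$. We set $W=W(\F_q)$ and $k_0=W[1/p]$, and write $\sigma$ for the Frobenius of $W$. The valuation $v$ on $\C_p$ is normalized by $v(p)=1$. For a real number $x$, we set $x^+=\max(x,0)$.

A torsor $X$ of period $P$ under $A$ is induced by a torsor under $A[P]$, so it has a closed point of degree at most $P^{2g}$. If $k'/k$ is finite, then $P(X_{k'})$ divides $P(X)$, and $P(X)$ divides $[k':k]P(X_{k'})$.

A point $x\in A^\vee(k)$ is the class of an extension of $A$ by $\mathbb G_m$. Let $\chi_X(x)\in\Br k=\Q/\Z$ be the image of $X$ under the corresponding coboundary map. By Tate duality \cite[Corollary I.3.4]{adt}, $X\mapsto\chi_X$ is an isomorphism from $H^1(k,A)$ onto the group of continuous characters of $A^\vee(k)$. For every finite extension $L/k$, the projection formula gives
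\begin{equation}\label{norm}
\chi_{X_L}=\chi_X\circ N_{L/k}.
\end{equation}

\begin{lemma}\label{bundle}
If $x\in A^\vee(k)=\mathrm{Pic}^0_{X/k}(k)$ is the class of a line bundle on $X$, then $\chi_X(x)=0$.
\end{lemma}
\begin{proof}
The automorphisms of the line bundle that cover translations of $X$ form an extension of $A$ by $\mathbb G_m$ with class $\pm x$. The complement of the zero section is a torsor under this extension, and it lifts $X$.
\end{proof}

The logarithm $\log\colon A^\vee(k)\to\Lie A^\vee$ has finite kernel, and its image is a $\Z_p$-lattice. For a linear form $\omega\colon\Lie A^\vee\to k$, the torsor $X_\omega$ is defined by
\[
\chi_{X_\omega}(x)=\Tr_{k/\Q_p}\omega(\log x)\in\Q_p/\Z_p .
\]
These are exactly the characters that vanish on the torsion subgroup. Hence the torsors $X_\omega$ form a subgroup of finite index in $H^1(k,A)$.

\begin{lemma}\label{slopes}
Let $\kappa$ be the number \eqref{kappa}.
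\begin{enumerate}
\item[(i)] The number $\mu=1/\kappa$ is the unique solution of $\sum_i(\mu-\lambda_i)^+=1$. In particular, $\mu>\lambda_1$, and deleting slopes does not increase $\kappa$.
\item[(ii)] We have $2g/(g+1)\leq\kappa(A)\leq g$. If $g\geq2$, then $\kappa(A)=g$ if, and only if, the reduction is ordinary.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (i) is the maximum of $i\mu-\lambda_1-\dots-\lambda_i$ for $0\leq i\leq h$, whence (i). In (ii), the term $i=2g$ of \eqref{kappa} gives the lower bound. A term with $i\leq g$ is at most $g$, with equality exactly when $i=g$ and $\lambda_g=0$. By the symmetry of the slopes, the term with $i=g+t>g$ is at most $(g+t)/(1+t)$. This is at most $g$, and less than $g$ if $g\geq 2$.
\end{proof}

\section{Differentials and isocrystals}

Until the end of Section \ref{upper}, $A$ extends to an abelian scheme $\cA$ over $\cO$ with special fiber $\bar A$. We set $M=\Hc(\bar A/W)$ and $D=M[1/p]$, and write $\varphi$ for the $\sigma$-linear Frobenius. \emph{In these sections, the constants implicit in $O(1)$ depend only on $A$ and $k$.}

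If $\mathcal Y$ is proper and flat over $\cO$, set $\mathcal Y_1=\mathcal Y\otimes\Z/p$. Since the ideal $(p)$ has divided powers, there is a functorial map $\ev\colon\Hc(\mathcal Y_1/W)\to H^1(\mathcal Y,\cO_{\mathcal Y})$. If $p^r\geq e$, the $r$-th power of the absolute Frobenius of $\cA_1$ factors through a morphism $\Phi_r\colon\cA_1\to\bar A$. The formula
\begin{equation}\label{pr}
\pr(\varphi^r\xi)=\ev(\Phi_r^*\,\xi)
\end{equation}
defines a $k_0$-linear map $\pr\colon D\to H^1(A,\cO_A)=\Lie A^\vee$ that is independent of $r$. The same formula with values in de Rham cohomology defines the Berthelot--Ogus isomorphism $k\otimes_{k_0}D\simeq\Hd(A/k)$ \cite[\S2]{bo}, under which $\pr$ is the projection modulo $\mathrm{Fil}^1$. In particular, $\pr(M)$ generates an $\cO$-lattice in $\Lie A^\vee$. The filtration is weakly admissible \cite{fo}: for every $\varphi$-stable subspace $D'\subset D$,
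\begin{equation}\label{wa}
\dim_k\big(\mathrm{Fil}^1\cap(k\otimes D')\big)\leq\text{the sum of the slopes of $D'$}.
\end{equation}

\begin{definition}
Let $\omega\colon\Lie A^\vee\to k$ be a nonzero linear form, and write $\omega(\xi)$ for $\omega(\pr\xi)$. We let $D_\omega$ be the quotient of $D$ by the largest $\varphi$-stable subspace on which $\omega$ vanishes. We call $\omega$ \emph{primitive} if $\omega(M)$ is contained in $\cO$ but not in $p\cO$.
\end{definition}

Every nonzero form is a power of $p$ times a primitive one. From now on $\omega$ is primitive. Comparing lattices in $\Lie A^\vee$, we obtain
\begin{equation}\label{period}
P(X_{\omega/p^a})=p^{\,a+O(1)}\qquad(a\geq0).
\end{equation}
Let $\lambda_1\leq\dots\leq\lambda_h$ be the slopes of $D_\omega$ and set $\mu=1/\kappa(\omega)$. As $\omega$ varies, these numbers take only finitely many values.

\begin{lemma}\label{mu1}
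We have $\mu\leq1$.
\end{lemma}
\begin{proof}
Suppose that all slopes of $D_\omega$ equal $1$. Then \eqref{wa}, applied to the kernel of $D\to D_\omega$, shows that $\mathrm{Fil}^1$ maps onto $k\otimes D_\omega$. This is impossible, because $\omega$ is nonzero and vanishes on $\mathrm{Fil}^1$. Thus $\lambda_1<1$. If $i$ is the multiplicity of $\lambda_1$, then $i\lambda_1$ is an integer, whence $1+i\lambda_1\leq i$.
\end{proof}

Now set
\[
Y=\{\xi\in D_\omega\colon \omega(\varphi^j\xi)\in\cO\text{ for all }j\geq0\}.
\]
This closed $W$-submodule contains the image of $M$ and contains no line, so it is a lattice. It is stable under $\varphi$. Let $v_Y(\xi)$ be the largest integer $w$ such that $\xi\in p^wY$, and let $\xi=\sum_\lambda\xi_\lambda$ be the slope decomposition of $\xi$.

\begin{lemma}\label{lattice}
Let $s=2g\,[\F_q:\F_p]$. For $\xi\in D_\omega$ and $j\geq0$, we have
\begin{align}
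v_Y(\xi)&=\min_{0\leq i<s}v(\omega(\varphi^i\xi))+O(1),\label{window}\\
v_Y(\varphi^j\xi)&=\min_\lambda\,(v_Y(\xi_\lambda)+\lambda j)+O(1).\label{growth}
\end{align}
The same holds after extension of scalars to $W(\overline{\F}_q)$.
\end{lemma}
\begin{proof}
The operator $\tau=\varphi^{[\F_q:\F_p]}$ is induced by the Frobenius endomorphism of $\bar A$. It is therefore semisimple and satisfies a monic equation of degree $2g$ over $\Z$. The equation shows that the conditions with $j<s$ suffice to define $Y$, which gives \eqref{window}. Let $R$ be the maximal order of the product of fields $\Q_p[\tau]\subset\mathrm{End}\,D$. Then $RY$ is a $\varphi$-stable lattice between $Y$ and $p^{-O(1)}Y$, and it is the direct sum of its slope components. For some $N>0$ depending only on $\bar A$, the map $p^{-N\lambda}\varphi^N$ acts on the component of slope $\lambda$ as a unit of $R$. This gives \eqref{growth}. These statements about lattices are preserved by the extension of scalars.
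\end{proof}

Let $\widehat{\cA}^{\,\vee}$ be the formal group of $\cA^\vee$. Below, $m$ always denotes a positive integer prime to $p$.

\begin{proposition}\label{cartier}
Let $\gamma\in\widehat{\cA}^{\,\vee}(t\cO[[t]])$ and write $\log\gamma=\sum_{i\geq1}b_it^i/i$. Then there are elements $y_m\in M$ such that, for all $m$ and all $j\geq 0$,
\[
b_{mp^j}-\pr(\varphi^jy_m)\in p^{\,j-O(1)}\Lie\cA^\vee.
\]
\end{proposition}
\begin{proof}
Let $M'=\Hc(\bar A^\vee/W)$. The Poincar\'e bundle defines a perfect pairing $M\times M'\to W$ with $\langle\varphi\xi,\varphi\xi'\rangle=p\,\sigma\langle\xi,\xi'\rangle$. With a suitable sign, its extension to de Rham cohomology satisfies $\langle\xi,\eta\rangle=\eta(\pr\xi)$ for every invariant differential $\eta$ on $A^\vee$. See \cite[\S5.1]{bbm} and \cite[\S3]{bo}.

The reduction $\bar\gamma$ of $\gamma$ modulo $\pi$ induces a map
\[
\bar\gamma^*\colon M'\to\Hd(W[[t]]/W)=\prod_{i\geq1}(W/iW)\,t^i\frac{dt}{t}
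\]
that commutes with Frobenius, where $\varphi(t)=t^p$. Its $i$-th component is $\langle\beta_i,-\rangle$ for some $\beta_i\in M$, which is determined modulo $iM$. Compatibility with Frobenius gives $\langle\beta_{pi}-\varphi\beta_i,\varphi M'\rangle\subset piW$, that is, $\beta_{pi}-\varphi\beta_i\in i\,\varphi M$. Hence every representative of $\beta_{pi}$ is the image under $\varphi$ of a representative of $\beta_i$. Since $M$ is compact, there is $y_m\in M$ with $\varphi^jy_m\equiv\beta_{mp^j}\bmod p^jM$ for all $j$.

Now fix $r$ with $p^r\geq e$. The absolute Frobenius commutes with $\gamma\bmod p$. Therefore, for $\xi'\in M'$, the pullback under $\gamma$ of $\Phi_r^*\xi'\in\Hd(\cA^\vee/\cO)$ is the image of $\bar\gamma^*(\varphi^r\xi')$ in $\Hd(\cO[[t]]/\cO)=\prod_i(\cO/i\cO)\,t^i\,dt/t$. The classes $\Phi_r^*\xi'$ generate an $\cO$-lattice, which contains $p^c\Hd(\cA^\vee/\cO)$ for some $c=O(1)$. Thus $p^c\eta(b_i)\equiv p^c\eta(\pr\beta_i)\bmod i\cO$ for every invariant differential $\eta$ on $\cA^\vee$, and the proposition follows.
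\end{proof}

\section{The multiple fiber of a torsor}\label{lower}

Let $X=X_{\omega/p^a}$, where $a\geq 0$, and choose a finite Galois extension $L/k$ and a trivialization $X_L\simeq A_L$. The resulting Galois action on $A_L$ differs from the standard one by translations, so it extends to $\cA\otimes\cO_L$. The quotient $\cX$ is a proper flat model of $X$ on which $\cA$ acts.

We use a breve for extension of scalars to the completion $\breve\cO$ of the maximal unramified extension of $\cO$, or to $W(\overline\F_q)$. Then $\breve\cX$ is the quotient of $\cA'=\cA\otimes\cO'$ by the inertia group, where $\cO'$ is a totally ramified extension of $\breve\cO$ of some degree $N$. Let $\rho\colon\cA'\to\breve\cX$ be the quotient map and let $Z$ be the reduced special fiber of $\breve\cX$. The following facts are known; compare \cite[\S8]{llr} and \cite{elw}.

\begin{lemma}\label{model}
The scheme $\breve\cX$ is regular and its special fiber is $p^nZ$ for some $n\geq0$. The map $\bar\rho\colon\bar A\otimes\overline\F_q\to Z$ is an isogeny of degree $p^n$. Further, $p^n$ divides $I(X)$ and the Euler characteristic of every coherent sheaf on $X$.
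\end{lemma}
\begin{proof}
The scheme $\breve\cX$ is normal, hence regular at some closed point of $Z$. Since $\cA(\breve\cO)$ permutes these points transitively, $\breve\cX$ is regular. The map $\bar\rho$ is finite, surjective and equivariant, so it identifies $Z$ with the quotient of its source by a finite subgroup scheme. Let $d$ be the multiplicity of $Z$. The map $\rho$ has degree $N$ and ramification index $N/d$ along $Z$, whence $\deg\bar\rho=d$.

The degree of a closed point of $X$ is the intersection number of its closure with $dZ$. Thus $d$ divides $I(X)$, which is a power of $p$. Finally, a coherent sheaf on $X$ extends to a perfect complex $F$ on $\breve\cX$, and its Euler characteristic is $\sum_{0\leq i<d}\chi(Z,F(-iZ)|_Z)$. The terms of this sum are equal because $\cO(Z)|_Z$ has finite order.
\end{proof}

\begin{lemma}\label{exp}
The form $\omega$ maps the image of $H^1(\cX,\cO_\cX)$ in $H^1(X,\cO_X)=\Lie A^\vee$ into $p^{a-2}\fd^{-1}$.
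\end{lemma}
\begin{proof}
For $\xi\in H^1(\cX,\cO_\cX)$, the class $\exp(p^2\xi)$ defines a line bundle on the $p$-adic completion of $\cX$, and hence on $\cX$. Pulling back to $\cA\otimes\cO_L$, we see that its class is a point $x\in A^\vee(k)$ with $\log x=p^2\xi$. By Lemma \ref{bundle}, $\Tr_{k/\Q_p}(p^{2-a}\omega(\xi))\in\Z_p$. Since the classes $\xi$ form an $\cO$-module, the lemma follows.
\end{proof}

\begin{theorem}\label{lowerthm}
There is a constant $c(\omega)$, independent of $a$, such that $n\geq\kappa(\omega)a-c(\omega)$.
\end{theorem}
\begin{proof}
Choose $r=n+O(1)$ with $p^r\geq ep^n$. The divisor of $p$ on $\breve\cX$ is $ep^nZ$. Hence the $r$-th power of the absolute Frobenius of $\breve\cX_1$ factors through a morphism $\Psi_r\colon\breve\cX_1\to Z$. We claim that
\begin{equation}\label{claim}
\ev(\Psi_r^*\,\xi)=\pr(\varphi^r\bar\rho^{\,*}\xi)\qquad\text{in }\ \breve\cO\otimes\Lie A^\vee
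\end{equation}
for all $\xi\in\Hc(Z/\breve W)$. Indeed, choose $r'\geq r$ with $p^{r'}\geq eN$. Then $\Psi_{r'}\circ\rho$ is the composite of $\cA'_1\to\breve\cA_1$, $\Phi_{r'}$ and $\bar\rho$. By \eqref{pr}, this proves \eqref{claim} with $r'$ in place of $r$. Equivalently, \eqref{claim} holds on $\varphi^{r'-r}\Hc(Z/\breve W)$. This subgroup contains $p^{r'-r}\Hc(Z/\breve W)$ and the target is torsion-free, whence the claim.

Let $\Lambda$ be the image of $\bar\rho^{\,*}\Hc(Z/\breve W)$ in $\breve D_\omega$. Since $\bar\rho$ has degree $p^n$, the lattice $\Lambda$ has colength at most $n$ in the image of $\breve M$. Its colength in $\breve Y$ is therefore at most $n+c'$, where $c'$ depends on $\omega$ but not on $a$.

On the other hand, $\Lambda$ is stable under $\varphi$. By \eqref{claim} and Lemma \ref{exp}, we have $v(\omega(\varphi^{r+i}\xi))\geq a-O(1)$ for all $\xi\in\Lambda$ and $i\geq0$. Since $\Lambda\subset\breve Y$, Lemma \ref{lattice} now gives $v_Y(\xi_\lambda)\geq(a-\lambda n)^+-O(1)$ for every slope $\lambda$. Comparing colengths, we find that, for every $i$,
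\[
n+c'+O(1)\geq\sum_{l=1}^h(a-\lambda_ln)^+\geq ia-(\lambda_1+\dots+\lambda_i)\,n.
\]
The theorem now follows from \eqref{kappa}.
\end{proof}

\section{A Schwarz lemma for iterates of Frobenius}\label{schwarz}

Let $A_{\inf}=W(\cO_{\C_p}^\flat)$, with its Frobenius $\varphi$ and its surjection $\theta\colon A_{\inf}\to\cO_{\C_p}$. The kernel of $\theta$ is generated by $\zeta=p-[p^\flat]$. Let
\[
\bA=A_{\inf}[\,\zeta^i/i!\colon i\geq1\,]\subset A_{\inf}[1/p].
\]
We have $\theta(\bA)=\cO_{\C_p}$. Since $\varphi(\zeta)=p-(p-\zeta)^p\in p\bA$ and $p^i/i!\in p\Z_p$ for $i\geq1$, the ring $\bA$ is stable under $\varphi$ and
\begin{equation}\label{divided}
\alpha\in\bA,\quad v(\theta(\alpha))\geq1\quad\Longrightarrow\quad\varphi(\alpha)\in p\bA.
\end{equation}
Let $\nu(\sum_i p^i[x_i])=\inf_i\,(i+v(x_i))$ be the Gauss valuation on $A_{\inf}[1/p]$ \cite[\S1.4]{ff}. It is nonnegative on $\bA$, and $v\circ\theta\geq\nu$. If $\varpi\in\C_p^\times$ has positive valuation, then $t\mapsto[\varpi^\flat]$ defines a map $W[[t]]\to A_{\inf}$ for which $\varphi(t)=t^p$, $\theta(t)=\varpi$ and
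\begin{equation}\label{gauss}
\nu\Big(\sum_i\alpha_it^i\Big)=\min_i\,(v(\alpha_i)+i\,v(\varpi)).
\end{equation}
There is no cancellation in \eqref{gauss}, because the terms of least valuation involve distinct powers of $p$.

We let $\varphi$ act diagonally on $\bA\otimes_WY$, and we extend $\nu$ to this module by taking the minimum over the coordinates in a basis of $Y$. We write $\omega_\theta=\theta\otimes\omega\colon\bA\otimes_WY\to\cO_{\C_p}$.

\begin{proposition}\label{key}
There is a constant $C_1\geq0$, depending only on $A$ and $k$, with the following property. If $\by\in\bA\otimes_WY$ satisfies $v(\omega_\theta(\varphi^i\by))\geq\mu i+C_1$ for $0\leq i<j$, then $\nu(\varphi^j\by)\geq\mu j-C_1$.
\end{proposition}
\begin{proof}
\emph{Step 1: a chain of modules.} Let $z=[\pi^\flat]$, so that $\theta(W[z])=\cO$. We define free $\bA$-modules $\fM_j\subset\bA\otimes Y$ of rank $h$, each with a basis $\mathbf e_j$ in $W[z]\otimes Y$ whose determinant is a nonzero constant. Let $\mathbf e_0$ be a basis of $Y$. Given $\mathbf e_j=(e_1,\dots,e_h)$, set
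\[
x_j=\min v(\omega_\theta(\fM_j))=\min_l v(\omega_\theta(e_l)).
\]
This number is nonnegative and finite. The values $\omega_\theta(e_l)$ lie in $k$. Hence, after permuting the basis and subtracting $W[z]$-multiples of $e_1$ from the other vectors, we may assume that $v(\omega_\theta(e_1))=x_j$ and $\omega_\theta(e_l)=0$ for $l\geq2$. We then set
\[
\mathbf e_{j+1}=(p\,\varphi e_1,\varphi e_2,\dots,\varphi e_h).
\]
By \eqref{divided},
\begin{equation}\label{step}
\by\in\fM_j,\quad v(\omega_\theta(\by))\geq x_j+1\quad\Longrightarrow\quad\varphi\by\in\fM_{j+1},
\end{equation}
and $\fM_{j+1}$ is generated by the elements $\varphi\by$ so obtained. Since $\fM_1\subset\fM_0$, induction shows that $\fM_{j+1}\subset\fM_j$ for all $j$. Thus the sequence $(x_j)$ is nondecreasing.

\smallskip
\emph{Step 2: comparison with constant lattices.} Write $\mathbf e_j=\mathbf e_j(0)\,U_j$, where $\mathbf e_j(0)$ is the value at $z=0$ and $U_j\in\mathrm{SL}_h(k_0[z])$. We have $\mathbf e_{j+1}=\varphi(\mathbf e_jB_j)$, where $B_j$ is the product of a matrix in $\mathrm{GL}_h(W[z])$ and $\mathrm{diag}(p,1,\dots,1)$. Consequently,
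\[
U_{j+1}-1=\varphi\Big(B_j(0)^{-1}\big((U_j-1)B_j+B_j-B_j(0)\big)\Big).
\]
For $r>0$, let $v_r$ be the Gauss valuation on $k_0[z]$ with $v_r(z)=r$. The last formula gives
\[
v_r(U_{j+1}-1)\geq\min\big(v_{pr}(U_j-1),\,pr\big)-1.
\]
By induction, $v_r(U_j-1)\geq\min_{i\geq1}(p^ir-i)$. Taking $r=1/e$ and using $\det U_j=1$, we obtain
\begin{equation}\label{bounded}
\nu(U_j)\geq-O(1)\qquad\text{and}\qquad\nu(U_j^{-1})\geq-O(1).
\end{equation}
Let $\Lambda_j\subset D_\omega$ be the lattice such that $\mathbf e_j(0)$ is a basis of $\varphi^j\Lambda_j$. Then $\Lambda_0=Y$, and $\Lambda_{j+1}$ has colength one in $\Lambda_j$. By \eqref{bounded} and \eqref{step}, the following hold for $\xi\in Y$:
\begin{enumerate}
\item[(a)] if $\xi\in\Lambda_j$, then $v(\omega(\varphi^j\xi))\geq x_j-O(1)$;
\item[(b)] if $v(\omega(\varphi^i\xi))\geq x_i+1$ for all $i<j$, then $\varphi^j\xi\in\fM_j$, whence $\xi\in p^{-O(1)}\Lambda_j$.
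\end{enumerate}

\smallskip
\emph{Step 3: counting lengths.} Let $\xi\in\Lambda_j$ and let $s$ be as in Lemma \ref{lattice}. Then $p^s\xi\in\Lambda_{j+s}$. By (a), \eqref{window} and the monotonicity of $(x_i)$,
\begin{equation}\label{deep}
v_Y(\varphi^i\xi)\geq x_i-O(1)\qquad(0\leq i\leq j).
\end{equation}
Set $d_\lambda(j)=\max_{0\leq i\leq j}(x_i-\lambda i)\geq0$. By \eqref{deep} and \eqref{growth}, every $\xi\in\Lambda_j$ satisfies $v_Y(\xi_\lambda)\geq d_\lambda(j)-O(1)$ for all $\lambda$. Conversely, by (b) and \eqref{growth}, if $v_Y(\xi_\lambda)\geq d_\lambda(j)$ for all $\lambda$, then $\xi\in p^{-O(1)}\Lambda_j$. Since $\Lambda_j$ has colength $j$ in $Y$, it follows that
\begin{equation}\label{volume}
\sum_{l=1}^hd_{\lambda_l}(j)=j+O(1)=\sum_{l=1}^h(\mu-\lambda_l)^+j+O(1),
\end{equation}
where the second equality is Lemma \ref{slopes}(i).

We have $d_\lambda(j)\geq(x_j-\lambda j)^+$ and $\lambda_1<\mu$. Hence \eqref{volume} implies that $x_j\leq\mu j+O(1)$ for all $j$. Therefore $d_\lambda(j)\leq(\mu-\lambda)^+j+O(1)$ for every $\lambda$, and \eqref{volume} forces $d_{\lambda_1}(j)\geq(\mu-\lambda_1)j-O(1)$. Choose $i\leq j$ with $d_{\lambda_1}(j)=x_i-\lambda_1i$. The right-hand side is at most $(\mu-\lambda_1)i+O(1)$, so $i=j-O(1)$. Thus $x_j\geq x_i\geq\mu j-O(1)$, and we have proved that
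\[
x_j=\mu j+O(1).
\]

\smallskip
\emph{Step 4: conclusion.} If $C_1$ is large enough, the hypothesis and \eqref{step} give $\varphi^j\by\in\fM_j$. By \eqref{bounded} and \eqref{deep}, every element of $\fM_j$ has $\nu\geq x_j-O(1)=\mu j-O(1)$.
\end{proof}

\section{The construction of splitting fields}\label{upper}

We call a polynomial $f=1+\alpha_1u+\dots+\alpha_Nu^N$ \emph{admissible of degree $N$} if $t^Nf(1/t)$ is an Eisenstein polynomial over $\cO$. If $\varpi$ is a root of the latter and $L=k(\varpi)$, then
\begin{equation}\label{logf}
\log f=-\sum_{i\geq1}\Tr_{L/k}(\varpi^i)\,u^i/i .
\end{equation}
Fix $a\geq0$. Let $\mathscr Y=\prod_mY$ be the compact group of series $\by=\sum_{p\nmid m}y_mt^m$ with $y_m\in Y$. If $\ell=\sum_{i\geq1}\ell_iu^i\in k[[u]]$ and $\ell_i\to0$, then
\[
[\ell,\by]=p^{-a}\sum_{p\nmid m}\ \sum_{j\geq0}\Tr_{k/\Q_p}\big(\ell_{mp^j}\,\omega(\varphi^jy_m)\big)\in\Q_p/\Z_p
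\]
defines a continuous character $[\ell,-]$ of $\mathscr Y$.

\begin{lemma}\label{criterion}
Let $f$ be admissible, let $L$ be as above and set $\ell=\log f$. If $[\ell,-]=0$ and $v(i\ell_i)\geq a-O(1)$ for all $i$, then the period of $X_{\omega/p^a}$ over $L$ is $O(1)$.
\end{lemma}
\begin{proof}
Since $\cO_L=\cO[\varpi]$, every point $x$ of the formal group of $A^\vee$ over $L$ has the form $\gamma(\varpi)$, with $\gamma$ as in Proposition \ref{cartier}. By \eqref{logf}, $\Tr_{L/k}\log x=-\sum_i\ell_ib_i$. By that proposition and the hypotheses, the character of $X_{\omega/p^a}$ maps $N_{L/k}(x)$ into $p^{-O(1)}\Z_p/\Z_p$. The formal group has index $\#\bar A^\vee(\F_q)$ in $A^\vee(L)$, so the lemma follows from \eqref{norm}.
\end{proof}

We first solve the equation $[\log f,-]=0$ to a fixed precision, without regard for the size of the degree.

\begin{lemma}\label{top}
Let $R\geq 0$. There is an admissible polynomial $f_1$, whose degree $d$ is bounded in terms of $A$, $k$ and $R$, such that $\ell=\log f_1$ satisfies
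\begin{equation}\label{chain}
\sum_{j\geq0}\Tr_{k/\Q_p}\big(\ell_{mp^j}\,\omega(\varphi^jy)\big)\in\Z_p
\end{equation}
for all $m$ and all $y\in D_\omega$ with $v_Y(y)\geq-R-m/(2ed)$.
\end{lemma}
\begin{proof}
Choose an integer $c\geq0$ such that $v(l)\leq c+l/(4e)$ for all integers $l\geq1$. If $f_1$ is any admissible polynomial of degree $d$, the expansion of $\log f_1$ in powers of $1-f_1$ gives $v(\ell_i)\geq3i/(4ed)-c$. Hence \eqref{chain} is automatic when $m/d\geq4e(R+c)$. It therefore suffices to obtain \eqref{chain} for all $m$ and all $y\in p^{-R'}Y$, where $R'=\lceil3R+2c\rceil$.

Let $\mathscr K$ be the group of series in $1+\pi u\cO[[u]]$, with coefficients tending to zero, whose logarithm has this property. It contains every such series that is congruent to $1$ modulo $\pi^{w_0}$, where $w_0=e(R'+2)$. The set $Y/p^{R'+c}Y$ is finite of bounded cardinality. Hence there is a bounded integer $r$ with $p^r>w_0$ such that $\varphi^{j+r}=\varphi^j$ on this set for all $j\geq r$. For $x\in\pi\cO$, the coefficients of $\log(1-xu)$ have valuation at least $-c$. It follows that
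\begin{equation}\label{relation}
\frac{1-xu^{i}}{1-xu^{i/p^r}}\in\mathscr K\qquad\text{if $x\in\pi\cO$ and $p^{2r}\mid i$.}
\end{equation}

Set $d=p^{rw_0}$ and let $\mathscr S$ be the ring of series $\sum\alpha_iu^i$ with $v(\alpha_i)\geq i/(ed)$. For $1\leq w<w_0$ we construct $G_w\in\mathscr K\cap\mathscr S$ that is a series in $u^{d/p^{rw}}$ and is congruent modulo $\pi^{w+1}$ to an admissible polynomial of degree $d$. Let $G_1$ be the series \eqref{relation} for $x=\pi$ and $i=d$. Suppose that $G_w$ is given and $w+1<w_0$. Consider its terms $xu^i$ with $i>d$ and $v(x)=(w+1)/e$. For these we have $i\leq(w+1)d$, so $i/p^r<d$, and $p^{2r}\mid i$. Let $G_{w+1}$ be the product of $G_w$ and the corresponding series \eqref{relation}. Modulo $\pi^{w+2}$, this replaces each such term $xu^i$ by $xu^{i/p^r}$, as required.

Finally, let $f_1$ be an admissible polynomial of degree $d$ congruent to $G_{w_0-1}$ modulo $\pi^{w_0}$. Then $f_1\in\mathscr K$.
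\end{proof}

Now set $C=C_1+2+v(\fd)$, where $C_1$ is given by Proposition \ref{key}. Assume that $a\geq 3C+4$. Since $\mu\leq1$, we may choose an integer $n\geq1$ such that
\[
b=a-\mu n\quad\text{satisfies}\quad3C+2\leq b\leq3C+3.
\]
Let $f_1$ be given by Lemma \ref{top} for $R=4C+4$, and set
\[
f_0(u)=f_1(u^{p^n}),\qquad N=dp^n,\qquad\varepsilon=1/(eN).
\]
The polynomial $f_0$ is admissible of degree $N$. We will perturb it by a polynomial that is small for the valuation
\[
|\ell|=\inf_{i\geq0}\big(v(\ell_i)-i\varepsilon-\mu\,(n-v(i))^+\big)\qquad(\ell=\textstyle\sum\ell_iu^i).
\]
Here a large value of $|\ell|$ means that $\ell$ is small. Since $v(i+i')\geq\min(v(i),v(i'))$, we have $|\ell\ell'|\geq|\ell|+|\ell'|$. Further, $|f_0|\geq0$ and $|1/f_0|\geq0$. Let $\mathscr P$ be the space of polynomials over $k$ of degree less than $N$ with zero constant term.

\begin{proposition}\label{linear}
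Let $\ell\in uk[[u]]$. Assume that either $|\ell|\geq b+C$ or $\ell=\log f_0$. Then there exists $\delta\in\mathscr P$ with $|\delta|\geq b-C$ and $[\delta/f_0,-]=[\ell,-]$.
\end{proposition}
\begin{proof}
The characters $[\delta/f_0,-]$ with $\delta\in\mathscr P$ and $|\delta|\geq b-C$ form a subgroup of the discrete dual of $\mathscr Y$. Let $\by\in\mathscr Y$ be annihilated by all of them. By Pontryagin duality, it suffices to prove that $[\ell,\by]=0$.

Let $\varpi$ be a root of $t^Nf_0(1/t)$, so that $v(\varpi)=\varepsilon$. Set $L_0=k(\varpi)$ and $k_1=k(\varpi^{p^n})$, and note that $[L_0:k_1]=p^n$. We regard $\by$ as an element of $\bA\otimes Y$ via $t\mapsto[\varpi^\flat]$, and set
\[
c_j=\omega_\theta(\varphi^j\by)=\sum_{p\nmid m}\omega(\varphi^jy_m)\,\varpi^{mp^j}\in L_0 .
\]
For $j<n$, let $L^{(j)}$ be the $k_1$-span of the powers $\varpi^i$ with $v(i)=j$, so that $c_j\in L^{(j)}$. We have $\Tr_{L_0/k_1}(\varpi^i)=0$ unless $p^n\mid i$. Hence the decomposition $L_0=k_1\oplus\bigoplus_{j<n}L^{(j)}$ is orthogonal for the trace form. Every fractional ideal of $L_0$ decomposes accordingly, because nonzero elements of different summands have different valuations.

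Fix $j<n$ and set $w=\lceil a-\mu j-C+1\rceil$. For $x\in L^{(j)}\cap p^w\fd_{L_0/k}^{-1}$, consider
\[
\ell^{\,x}=\Tr_{L_0/k}\frac{x}{1-\varpi u}=\sum_{i\geq0}\Tr_{L_0/k}(x\varpi^i)\,u^i .
\]
The $i$-th coefficient vanishes unless $v(i)=j$, and its valuation is at least $w+\lfloor i/N\rfloor/e\geq w+i\varepsilon-1$. Thus $\delta=f_0\,\ell^{\,x}$ lies in $\mathscr P$ and $|\delta|\geq w-1-\mu(n-j)\geq b-C$. By the choice of $\by$,
\[
p^{-a}\Tr_{L_0/\Q_p}(xc_j)=[\ell^{\,x},\by]=0\quad\text{in }\Q_p/\Z_p .
\]
By orthogonality, the left-hand side vanishes for all $x\in p^w\fd_{L_0/k}^{-1}$. It follows that $v(c_j)\geq a-w-v(\fd)\geq\mu j+C_1$. Proposition \ref{key} and \eqref{gauss} now yield
\begin{equation}\label{coeff}
v_Y(\varphi^jy_m)\geq\mu j-C-mp^j\varepsilon\qquad(0\leq j\leq n).
\end{equation}

Since $\varphi Y\subset Y$, we deduce that $v(\omega(\varphi^jy_m))\geq\mu\min(j,n)-C-mp^j\varepsilon$ for all $j$. If $|\ell|\geq b+C$, then every product $p^{-a}\ell_{mp^j}\,\omega(\varphi^jy_m)$ is therefore integral, whence $[\ell,\by]=0$.

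If $\ell=\log f_0$, then $[\ell,\by]$ is the sum over $m$ of the expressions \eqref{chain} for $\log f_1$ and $y=p^{-a}\varphi^ny_m$. By \eqref{coeff} with $j=n-1$, we have
\[
v_Y(y)\geq-b-1-C-m/(ped)\geq-R-m/(2ed).
\]
Thus $[\ell,\by]=0$ by Lemma \ref{top}.
\end{proof}

Note that $C$ was chosen before $d$. This is possible because the constant in Proposition \ref{key} does not depend on $\varpi$.

\begin{theorem}\label{upperthm}
For every primitive $\omega$ and every $a\geq0$, the torsor $X_{\omega/p^a}$ has a closed point of degree at most $p^{\,\kappa(\omega)a+O(1)}$.
\end{theorem}
\begin{proof}
By \eqref{period}, we may assume that $a\geq3C+4$, and we keep the preceding notation. Set $\beta=b-C\geq2$ and $Q(\delta)=\log(1+\delta/f_0)-\delta/f_0$. If $|\delta|,|\delta'|\geq\beta$, the logarithmic series gives
\begin{equation}\label{quadratic}
|Q(\delta)-Q(\delta')|\geq|\delta-\delta'|+\beta-1.
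\end{equation}
Set $\delta_0=0$. For $r\geq1$ we construct $\delta_r\in\mathscr P$ such that
\[
|\delta_r-\delta_{r-1}|\geq\beta+r-1\qquad\text{and}\qquad[\,\log f_0+\delta_r/f_0+Q(\delta_{r-1}),-]=0 .
\]
Proposition \ref{linear} provides $\delta_1$. Given $\delta_r$, set $\ell=Q(\delta_{r-1})-Q(\delta_r)$. By \eqref{quadratic} and the inequality $b\geq3C+2$,
\[
|\ell|\geq2\beta+r-2\geq b+C+r.
\]
Let $\delta$ be the polynomial attached to $p^{-r}\ell$ by Proposition \ref{linear}. Then $\delta_{r+1}=\delta_r+p^r\delta$ has the required properties.

Now take $r=a$. Then $|\ell|\geq a$, so that $[\ell,-]=0$. Hence $f=f_0+\delta_r$ satisfies $[\log f,-]=0$. It is admissible of degree $N$.

We check the remaining hypothesis of Lemma \ref{criterion}. By \eqref{logf} for $f_1$, the product of $i$ and the $i$-th coefficient of $\log f_0$ has valuation at least $n\geq a-b$. Since $|\log(1+\delta_r/f_0)|\geq\beta$ and $\mu\leq1$, the corresponding product for $\log(1+\delta_r/f_0)$ has valuation at least
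\[
v(i)+\beta+\mu(n-v(i))^+\geq\beta+\mu n=a-C .
\]
Thus $X_{\omega/p^a}$ has bounded period over the field $L$ defined by $f$, and therefore has a point over an extension of $L$ of bounded degree. Finally, $[L:k]=dp^n$, where $d=O(1)$ and $n\leq a/\mu=\kappa(\omega)a$.
\end{proof}

\section{The period-index theorems}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $\omega$ is primitive. The two asymptotic formulas then follow from \eqref{period}, Lemma \ref{model} and Theorems \ref{lowerthm} and \ref{upperthm}. They show that the limit superior is at least $\max_\omega\kappa(\omega)$.

For the reverse inequality, choose a finite extension $k'/k$ that splits a set of representatives of $H^1(k,A)$ modulo the subgroup of the torsors $X_\omega$. Every torsor $X$ becomes isomorphic over $k'$ to some $X_{\omega/p^a}$, where $\omega$ is primitive and $a\in\Z$, and $P(X_{\omega/p^a})\leq[k':k]P(X)$. If $a<0$, then $P(X)$ is bounded. The constants in \eqref{period} and in Theorem \ref{upperthm} do not depend on $\omega$. Hence there is a constant $C'$ such that every $X$ has a closed point of degree at most
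\begin{equation}\label{uniform}
C'\,P(X)^{\max_\omega\kappa(\omega)}.
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After a fixed finite extension, we may assume that $A$ has good reduction. Since $\kappa(\omega)\leq\kappa(A)$ by Lemma \ref{slopes}(i), assertion (i) follows from \eqref{uniform}.

For (ii), suppose that the largest $\varphi$-stable subspace of $D$ on which $\omega$ vanishes lies in the kernel of $\pr$. By \eqref{wa}, all its slopes then equal $1$. Since $\kappa(A)\geq1$, such slopes do not contribute to the equation of Lemma \ref{slopes}(i), whence $\kappa(\omega)=\kappa(A)$. By Theorem \ref{main2}, it suffices to find such an $\omega$.

Let $k'/k$ be totally ramified of degree $g$. This extension does not change $D$. Choose a $k$-linear isomorphism $\Lie A^\vee\to k'$, and let $\omega$ be its $k'$-linear extension. Then $\omega$ and $\pr$ have the same kernel on $D$, as required. If the characteristic polynomial of Frobenius has no multiple roots, then $D$ has only finitely many $\varphi$-stable subspaces, and a general $\omega$ over $k$ has the required property.
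\end{proof}

The obstruction to the existence of a Poincar\'e bundle on $X\times A^\vee$ is a class $\beta_X\in\Br A^\vee\subset\Br k(A^\vee)$. Up to sign, it is the coboundary of $X$ for the universal extension of $A$ by $\mathbb G_m$. Hence it is additive in $X$, and its value at $x\in A^\vee(k)$ is $\pm\chi_X(x)$.

\begin{corollary}\label{brauer}
Assume that $A$ has good reduction and fix $\omega\neq0$. The classes $\beta_a\in\Br k(A^\vee)$ attached to the torsors $X_{\omega/p^a}$ satisfy $p\beta_{a+1}=\beta_a$. They have period $p^{\,a+O(1)}$ and index $p^{\,\kappa(\omega)a+O(1)}$.
\end{corollary}
\begin{proof}
Let $X=X_{\omega/p^a}$. By the preceding remarks, the period of $\beta_X$ is $P(X)$, and its index divides $I(X)$. Let $E$ be a coherent sheaf on $A^\vee$, twisted by $-\beta_X$, whose rank is the index of $\beta_X$. Its Fourier--Mukai transform with respect to the twisted Poincar\'e bundle is an untwisted complex on $X$. Computing over $\bar k$, we see that this complex has Euler characteristic $(-1)^g\operatorname{rank}E$ \cite{mu}. Now apply Lemma \ref{model} and Theorem \ref{lowerthm}.
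\end{proof}

\begin{examples}\indent
\begin{enumerate}
\item[(a)] Let $E$ be an elliptic curve over $\Q_p$ with good supersingular reduction, let $\eta\neq0$ be an invariant differential and set $A=E\times E$. Over $k=\Q_p(\sqrt p)$, the form $\omega=(\eta,\sqrt p\,\eta)$ has $\kappa(\omega)=4/3$. Thus $X_{\omega/p^a}$ is a product of two curves of genus one, each of index $p^{a+O(1)}$, and it has index $p^{4a/3+O(1)}$. Over $\Q_p$, every nonzero form has $\dim D_\omega=2$ and $\kappa(\omega)=1$. Hence the extension in Theorem \ref{main}(ii) cannot be omitted.
\item[(b)] Every rational number $r/s\geq2$ is equal to $\kappa(A)$ for some $A$. Indeed, take the slopes $(s-1)/r$ and $1-(s-1)/r$, each with multiplicity $r$. They are the slopes of an abelian variety over a finite field \cite{ht}, and this variety lifts to characteristic zero \cite{no}. Its exponent is $\max\big(r/s,\,2r/(r+1)\big)=r/s$.
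\end{enumerate}
\end{examples}

\end{document}
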